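\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{rema}{Remark}
\newtheorem{defi}[rema]{Definition}

\def\RR{{\mathbb R}} \def\PP{{\mathbb P}} \def\EE{{\mathbb E}}
\def\cE{{\cal E}} \def\cT{{\cal T}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\id}{\operatorname{id}}

\title{Non-zero Lyapunov exponents are typical\\ in the setting of Pesin theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compose an arbitrary volume-preserving $C^{1+\beta}$-diffeomorphism of a closed manifold of dimension at least two with a random diffeomorphism that is as close to the identity as we wish in the $C^{1+\alpha}$-topology. The perturbation is drawn only once, its law does not depend on the initial map, and $\alpha>0$ depends only on $\beta$ and on the dimension. We prove that the resulting map almost surely has a simple Lyapunov spectrum at Lebesgue almost every point, and hence positive metric entropy. The same holds for symplectic maps. For these, and in particular for all area-preserving maps of surfaces, no exponent vanishes, so that Pesin theory applies to almost every orbit. We also prove that simplicity of the spectrum is prevalent among conservative $C^1$-diffeomorphisms, in contrast with the Ma\~n\'e--Bochi theorem.
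\end{abstract}

\section{Introduction}

Pesin theory \cite{Pe} rests on two hypotheses: the derivative is H\"older continuous, and the Lyapunov exponents do not vanish. The first one cannot be dropped. Pugh \cite{Pu} showed this for a single orbit, and Bonatti, Crovisier and Shinohara \cite{BCS} for hyperbolic measures of locally generic diffeomorphisms. It can be traded for an assumption on the Oseledets splitting \cite{ABC,CMZ}. This paper is about the second hypothesis, when the invariant measure is the volume.

Examples with non-zero exponents almost everywhere exist on every closed manifold of dimension at least two \cite{Ka,DP}. How frequent they are is much less clear. In the $C^1$-topology, a generic area-preserving map is Anosov or has zero exponents almost everywhere \cite{Bo1}; see \cite{ACW1,ACW2} for higher dimensions. Non-zero exponents on a set of positive volume are nevertheless $C^1$-dense \cite{LY}, and they can be created in the presence of a dominated splitting \cite{SW,BB}. In finer topologies, the known results need a special mechanism or concern special maps. Berger and Turaev \cite{BT} obtain positive metric entropy by perturbing a surface map near an elliptic periodic orbit, and positive entropy for the standard map with large parameter is the subject of the recent preprints \cite{OA,Sl}. Two questions remain:
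\begin{itemize}
\item Can the hyperbolicity of the volume be obtained from an \emph{arbitrary} map, by a perturbation which is small in a class where Pesin theory holds?
\item Is it then produced by a \emph{typical} perturbation, in the sense of probability?
\end{itemize}

The first question has been formulated as follows, see \cite{Pe2,PC}.

\begin{conj}[Pesin]\label{c.pesin}
Every volume-preserving $C^{1+\alpha}$-diffeomorphism is a $C^{1+\alpha}$-limit of volume-preserving diffeomorphisms whose Lyapunov exponents are non-zero on a set of positive volume.
\end{conj}

Let $M$ be a closed manifold of dimension $d\geq 2$, endowed with a volume form or with a symplectic form. A map is \emph{conservative} if it preserves the given form, and $m$ denotes the associated probability measure. A conservative diffeomorphism has \emph{simple spectrum} if its Lyapunov exponents satisfy $\lambda_1(x)>\dots>\lambda_d(x)$ at $m$-almost every point. Our main result is the following.

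\begin{theo}\label{t.main}
For every $\beta\in(0,1]$ there is $\alpha\in(0,\beta)$, depending only on $\beta$ and $d$, with the following property. Every $C^{1+\alpha}$-neighborhood of the identity carries a probability measure $\nu$ on conservative diffeomorphisms such that, for every conservative $C^{1+\beta}$-diffeomorphism $f$ and for $\nu$-almost every $h$, the diffeomorphism $h\circ f$ has simple spectrum.
\end{theo}

The exponents of a conservative map have zero sum, and in the symplectic case they satisfy $\lambda_{d+1-i}=-\lambda_i$. The entropy formula and the spectral decomposition of \cite{Pe} therefore give:

\begin{coro}\label{c.main}
In Theorem~\ref{t.main}, $h\circ f$ almost surely has positive metric entropy, and at almost every point at most one of its exponents vanishes.

If $M$ is a surface, or more generally in the symplectic case, no exponent vanishes. Almost every point then has stable and unstable manifolds of complementary dimensions, and $m$ has at most countably many ergodic components, each of them Bernoulli up to a finite period.
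\end{coro}

Thus every $C^2$ area-preserving or symplectic diffeomorphism is a $C^{1+\alpha}$-limit of diffeomorphisms that are non-uniformly hyperbolic on a set of \emph{full} volume. For these maps we obtain a strong form of Conjecture~\ref{c.pesin}, up to a loss in the H\"older exponent.

\begin{rema}
Our exponent $\alpha$ is small. Some restriction on the regularity is necessary: for large $r$, KAM theory provides $C^r$-open sets of area-preserving maps with zero exponents on a set of positive area. We do not prove ergodicity. For volume-preserving maps in dimension $d\geq 3$, we do not exclude that one exponent vanishes.
\end{rema}

In the class $C^1$ there is no loss of regularity.

\begin{theo}\label{t.c1}
Every $C^1$-neighborhood of the identity carries a probability measure $\nu$ on conservative diffeomorphisms such that, for every conservative $C^1$-diffeomorphism $f$ and for $\nu$-almost every $h$, the diffeomorphism $h\circ f$ has simple spectrum.
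\end{theo}

In other words, simple spectrum is \emph{prevalent} in the sense of \cite{Ch,HSY}. On a surface which is not a torus, the same property is meager by \cite{Bo1}.

If a new perturbation is drawn at each iteration, the growth of the derivative can be studied with the methods that go back to Furstenberg \cite{Fu}; see \cite{BXY} for the standard map and \cite{AFGQ} for the gaps between exponents. Our perturbation is frozen, and the difficulty is that orbits come back to places where it has already acted. We use independent local perturbations at all scales. As long as an orbit avoids its own past at some scale, the noise of that scale is new to it. A weak bound on close returns then shows that growth obtained at a large finite time is never lost. A much stronger bound, at a sparse sequence of times, is needed to start the growth, and this is where the H\"older continuity of $Df$ enters.

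Several ingredients have earlier counterparts. Random compositions of local perturbations were used by Bochi \cite{Bo2}, with the opposite aim of lowering the exponents. Close returns for prevalent maps were studied by Kaloshin and Hunt \cite{KH}. Comparing finite-time exponents at times $t$ and $2t$ is an idea of Goldstein and Schlag \cite{GS}, and the $L^2$ approach to Furstenberg's theorem is due to Virtser \cite{Vi}.

In Section~\ref{s.reduction} we deduce Theorem~\ref{t.main} from two statements, which are proved in Sections~\ref{s.criterion} and~\ref{s.separation}. The elementary perturbations are built in Section~\ref{s.kicks}, and Theorem~\ref{t.c1} is proved in Section~\ref{s.c1}.

\section{Random diffeomorphisms with simple spectrum}\label{s.reduction}

We begin with some notation. We set $G=\mathrm{SL}(d,\RR)$ or $G=\mathrm{Sp}(d,\RR)$ according to the form, and $K=G\cap \mathrm{SO}(d)$. In the symplectic case the basis vector $e_j$ is paired with $e_{d+1-j}$. We fix a Riemannian metric such that each tangent space has an orthonormal basis in which the form is standard. We also fix a finite atlas in which the form is standard (Moser, Darboux), each chart extending beyond the closure of its domain. Norms of maps are read in these charts. The letters $C,c$ denote positive constants, which may change from line to line and never depend on the scales or the times under consideration.

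A conservative linear map $A$ has singular values $s_1\geq\dots\geq s_d$. We write $N_i(A)=s_1\cdots s_i$ for the norm of its $i$-th exterior power, so that $N_0=N_d=1$ and $\|A^{-1}\|\leq\|A\|^{d-1}$. Every $A\in G$ has a Cartan decomposition $A=k\operatorname{diag}(s_1,\dots,s_d)k'$ with $k,k'\in K$. The exponents of a conservative diffeomorphism $g$ are given by
$$\lambda_1(x)+\dots+\lambda_i(x)=\lim_{n\to\infty}\tfrac1n\log N_i(Dg^n(x)).$$

When $g$ is random, $\PP$ and $\EE$ refer to the choice of $g$ and of an independent point $x_0$ with law $m$. Each iterate $x_n=g^n(x_0)$ has law $m$ and is independent of $g$. The \emph{separation} of the orbit up to time $T$ is
$$\sep_T=\min_{0\leq i<n\leq T}d(x_i,x_n).$$

\begin{defi}\label{d.kick}
A \emph{kick of scale $r$ and strength $\theta$} is a random smooth conservative diffeomorphism $u$, which is a function of finitely many independent random variables, each attached to a point of $M$. We require the following at every $x\in M$, with a constant $C_0$ depending only on $M$.
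\begin{itemize}
\item[(K-1)] $|u(x)-x|\leq C_0\theta r$, \ $\|Du(x)-I\|\leq C_0\theta$ \ and \ $\|D^2u(x)\|\leq C_0\theta/r$.
\item[(K-2)] The germ of $u$ at $x$ depends only on the variables attached to points at distance at most $r$ from $x$.
\item[(K-3)] The point $u(x)$ has density at most $C_0(\theta r)^{-d}$. In a chart around $x$, the jet $(u(x),Du(x))$ has density at most $C_0(\theta r)^{-d}\theta^{-\dim G}$ with respect to the product of the Lebesgue and Haar measures.
\item[(K-4)] There is a measure $\nu_x$ on jets at $x$, of mass at least $1/C_0$, with the following property. For every conservative linear map $l$ of $T_xM$ with $\|l-I\|\leq\theta/C_0$, the law of $(u(x),Du(x))$ dominates the image of $\nu_x$ under $(y,A)\mapsto(y,Al)$.
\end{itemize}
\end{defi}

\begin{prop}\label{p.kicks}
There is $C_0$ such that kicks exist for all small $r$ and $\theta$.
\end{prop}

The proof is postponed to Section~\ref{s.kicks}. Given $\Lambda\geq1$, we say that a random diffeomorphism $g$ \emph{contains} the kick $u$ if $g=\Psi'\circ u\circ\Psi$, where $(\Psi,\Psi')$ is a pair of conservative $C^1$-diffeomorphisms, independent of $u$, which are $\Lambda$-Lipschitz together with their inverses. The constant $\Lambda$ will be the same for all the kicks contained in a given $g$.

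Theorem~\ref{t.main} will follow from the next two results.

\begin{theo}\label{t.criterion}
Let $g$ be a random conservative $C^1$-diffeomorphism such that:
\begin{itemize}
\item[(\ref{t.criterion}-1)] for every large $j$, it contains a kick of scale $2^{-j}$ and strength at least $2^{-3j/5}$;
\item[(\ref{t.criterion}-2)] for some sequence of integers $T_k\to\infty$, it contains kicks of scale $r_k$ and strength at least $T_k^{-1/10}$, and $\PP(\sep_{T_k}\leq 2\Lambda r_k)\to0$.
\end{itemize}
Then $g$ almost surely has simple spectrum.
\end{theo}

\begin{theo}\label{t.separation}
For every $\beta\in(0,1/2]$ there are $\kappa=\kappa(\beta,d)\in(0,\beta)$ and, for each small $S>0$, a random smooth conservative diffeomorphism $\tau_S$ satisfying
$$|\tau_S-\id|\leq CS,\qquad \|D\tau_S-I\|\leq CS^\kappa,\qquad\|D^2\tau_S\|\leq C/S,$$
with the following property. Let $F$ and $e$ be conservative diffeomorphisms such that $F$ and $F^{-1}$ have $C^{1+\beta}$-norm at most $S^{-\kappa}$, and $e$ moves points by at most $S^2$. Let $T=\lfloor S^{-\kappa/2}\rfloor$. Then for the random diffeomorphism $F\circ e\circ\tau_S$ one has
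$$\PP(\sep_T\leq S^{3/2})\longrightarrow0\quad\text{as }S\to0,$$
uniformly in $F$ and $e$.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{t.main} from Theorems~\ref{t.criterion} and~\ref{t.separation}]
We may assume $\beta\leq1/2$. Set $\alpha=\kappa/50$. We use a standard fact: if $0\leq\gamma<1$ and the sum $\sum\|u_n-\id\|_{C^{1+\gamma}}$ is small, then $u_n\circ\dots\circ u_1$ converges in $C^{1+\gamma}$ to a diffeomorphism whose distance to the identity is at most $C$ times this sum. By (K-1), a kick is $C\theta r^{-\gamma}$-close to the identity in $C^{1+\gamma}$.

Fix $j_0$ large and $S_1$ small, and set $S_{k+1}=\exp(-1/S_k)$ and $T_k=\lfloor S_k^{-\kappa/2}\rfloor$. Take the following random diffeomorphisms, all independent:
\begin{itemize}
\item for $j\geq j_0$, a kick $u_j$ of scale $2^{-j}$ and strength $2^{-3j/5}$;
\item for $k\geq1$, the map $\tau_k=\tau_{S_k}$ and a kick $\ell_k$ of scale $S_k^2$ and strength $T_k^{-1/10}$.
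\end{itemize}
The composition $u_\infty=\cdots\circ u_{j_0+1}\circ u_{j_0}$ converges in $C^{1+1/2}$. The maps $\tau_k$ and $\ell_k$ are $CS_k^{\kappa/100}$-close to the identity in $C^{1+\alpha}$. Hence
$$h=\cdots\circ(\ell_2\circ\tau_2)\circ(\ell_1\circ\tau_1)\circ u_\infty$$
is well defined, and it lies in the prescribed neighborhood if $j_0$ is large and $S_1$ is small. Let $\nu$ be its law.

Given $f$, the map $g=h\circ f$ contains all the kicks $u_j$ and $\ell_k$, with a constant $\Lambda$ depending only on $f$. This gives (\ref{t.criterion}-1). Now write $g=e_k\circ\tau_k\circ F_k$. The $C^{1+\beta}$-norms of $F_k^{\pm1}$ are at most $C(f)\,k\,S_{k-1}^{-2}$, which is smaller than $S_k^{-\kappa}$ for large $k$. The map $e_k$ moves points by at most $S_k^2$. The pair $(F_k,e_k)$ is independent of $\tau_k$, and the conservative $\Lambda$-Lipschitz map $F_k$ conjugates $g$ to $F_k\circ e_k\circ\tau_k$. Conditioning on this pair, Theorem~\ref{t.separation} gives $\PP(\sep_{T_k}\leq S_k^{3/2}/\Lambda)\to0$ for $g$. So (\ref{t.criterion}-2) holds with the kicks $\ell_k$.
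\end{proof}

\section{From finite time to infinite time (Theorem~\ref{t.criterion})}\label{s.criterion}

We first make precise in which sense a frozen perturbation can look new. Let $u$ be a random diffeomorphism which is a function of finitely many independent variables, such that its germ at a point $y$ depends only on a subfamily $V(y)$. Consider a procedure which evaluates the jet of $u$ successively at points $y_1,\dots,y_N$. Each $y_n$ is a function of the previous outcomes and of a random datum independent of $u$. Give a label to each evaluation. The \emph{decoupled procedure} is obtained by using a separate independent copy of $u$ for each label.

\begin{lemm}\label{l.decoupling}
Restricted to the event that $V(y_n)\cap V(y_{n'})=\emptyset$ whenever $n$ and $n'$ have different labels, the joint law of the datum and the outcomes is the same for the two procedures.
\end{lemm}

\begin{proof}
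Fix the datum, and fix pairwise disjoint sets of indices $I_\ell$, one for each label $\ell$. Build a family of variables $\xi$ by taking those with index in $I_\ell$ from the copy labeled $\ell$, and the remaining ones from a further copy. It has the same law as the family defining $u$. By induction on the evaluations, the decoupled procedure consults exactly $I_\ell$ under the label $\ell$, for every $\ell$, if and only if the original procedure run with $\xi$ does so. In that case they have the same outcomes. It remains to sum over the finitely many choices of $(I_\ell)$.
\end{proof}

If $g=\Psi'\circ u\circ\Psi$ contains a kick of scale $r$, then by (K-2) the iterations at $x_n$ and $x_{n'}$ consult disjoint sets of variables of $u$ as soon as $d(x_n,x_{n'})>2\Lambda r$.

Our first application is a bound on close returns. What matters is that one can take $\gamma<1$ in it.

\begin{lemm}\label{l.return}
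Assume that for every large $j$ the map $g$ contains a kick of scale $2^{-j}$ and strength at least $2^{-\eta j}$. If $\gamma>\log_2(1+\eta)$, then for every large $t$,
$$\PP\big(\sep_t\leq\exp(-t^\gamma)\big)\leq1/t.$$
\end{lemm}

\begin{proof}
Fix $b>1+\eta$ with $\log_2b<\gamma$. Let $p(t,s)$ be the maximum of $\PP(d(x_0,x_n)\leq s)$ over $1\leq n\leq t$, with $p(0,s)=0$. We claim that for $t\geq1$ and $0<s<1$,
\begin{equation}\label{e.recursion}
p(t,s)\leq t\,p(\lfloor t/2\rfloor,s^{1/b})+Cs^c.
\end{equation}
We may assume that $s$ is small. Fix $n\leq t$ and let $k=\lfloor n/2\rfloor$. The indices $0\leq i<n$ satisfy $|i-k|\leq\lfloor t/2\rfloor$. So the probability that $d(x_i,x_k)\leq s^{1/b}$ for one of them other than $k$ is bounded by the first term of~\eqref{e.recursion}.

Outside this event we apply Lemma~\ref{l.decoupling} to the kick $u$ whose scale $r=2^{-j}$ satisfies $2\Lambda r\leq s^{1/b}<4\Lambda r$. We use an independent copy $u^*$ at the iteration from $x_k$ to $x_{k+1}$, and $u$ at all the others. Given $g$ and $x_0$, the endpoint of the decoupled orbit is the image of $u^*(\Psi(x_k))$ under a fixed conservative diffeomorphism. By (K-3), it lies in $B(x_0,s)$ with probability at most
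$$C(s/r^{1+\eta})^d\leq Cs^{d(1-(1+\eta)/b)}.$$
This proves~\eqref{e.recursion}.

Iterating it $\lfloor\log_2t\rfloor+1$ times, we obtain for $t\geq2$
$$p(t,s)\leq\exp(C\log^2t)\,s^{\,c\,t^{-\log_2b}}.$$
For $s=\exp(-t^\gamma)$ this decays faster than any power of $t$. We conclude by summing over the pairs of times.
\end{proof}

The next proposition says that finite-time exponents are close to the true ones. We set $\varphi^i_n=\log N_i(Dg^n(x_0))$ and $\Sigma_i=\lambda_1(x_0)+\dots+\lambda_i(x_0)$.

\begin{prop}\label{p.junction}
Under (\ref{t.criterion}-1), for every $i$ and every large $T$,
$$\EE\big[\varphi^i_T/T-\Sigma_i\big]\leq CT^{-1/4}.$$
\end{prop}

\begin{proof}
We first prove an estimate in $G$. Let $P(L)$ be the leading $i\times i$ minor of $L\in G$. It is a non-zero analytic function on a connected group, so $|P|^{-p}$ is locally integrable for some $p>0$. For $A,B\in G$, the Cartan decomposition gives $k,k'\in K$ such that
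$$N_i(BLA)\geq N_i(B)N_i(A)\,|P(kLk')|\quad\text{for all }L\in G.$$
Since the Haar measure is bi-invariant, every compact set $X\subset G$ satisfies
\begin{equation}\label{e.minor}
\int_X\Big(\frac{N_i(B)N_i(A)}{N_i(BLA)}\Big)^p\,dL\leq C(X),\quad\text{uniformly in }A,B.
\end{equation}

Now consider the loss at time $t$,
$$\Delta_t=\log N_i(Dg^t(x_0))+\log N_i(Dg^t(x_t))-\log N_i(Dg^{2t}(x_0))\in[0,Ct].$$
Let $s=\exp(-(2t)^{3/4})$. Since $\log_2(8/5)<3/4$, Lemma~\ref{l.return} shows that the event $\sep_{2t}\leq s$ contributes at most $C$ to $\EE\Delta_t$.

On its complement we apply Lemma~\ref{l.decoupling} to the kick whose scale $r=2^{-j}$ satisfies $2\Lambda r\leq s<4\Lambda r$, using an independent copy at the iteration from $x_t$ to $x_{t+1}$ only. Let $(y,L)$ be the jet of this copy at $\Psi(x_t)$, in a chart. The derivative along the decoupled orbit of length $2t$ has the form $B(y)LA$, where $A$ and the function $B$ are determined by $g$ and $x_0$. The derivatives along its two halves are $A$ and $B(y)$, up to bounded factors with bounded inverses. The decoupled loss is thus non-negative and at most $C+\log Z$, where
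$$Z=\frac{N_i(B(y))N_i(A)}{N_i(B(y)LA)}.$$
By (K-1), $L$ stays in a fixed compact set. By (K-3) and~\eqref{e.minor}, $\EE Z^p\leq Cr^{-C}$. Jensen's inequality gives $\EE\log Z\leq Cj\leq Ct^{3/4}$.

We have proved that $2\EE\varphi^i_t-\EE\varphi^i_{2t}=\EE\Delta_t\leq Ct^{3/4}$ for large $t$. Divide by $2t$ and sum over $t=T,2T,4T,\dots$. Since $\EE\varphi^i_n/n\to\EE\Sigma_i$, the result follows.
\end{proof}

We now turn to independent kicks, for which we need a quantitative form of Furstenberg's theorem.

\begin{prop}\label{p.growth}
Let $\Psi,\Psi'$ be conservative $C^1$-diffeomorphisms, let $u^{(1)},\dots,u^{(N)}$ be independent kicks of strength $\theta$, and set $g_n=\Psi'\circ u^{(n)}\circ\Psi$. For every $x\in M$ and $1\leq i<d$, the singular values of $D(g_N\circ\dots\circ g_1)(x)$ satisfy
$$\EE\big[(s_{i+1}/s_i)^{1/2}\big]\leq C\exp(-c\,\theta^2N),$$
where $C$ and $c$ depend only on $M$.
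\end{prop}

\begin{proof}
Consider the bundle of complete flags $\xi=(V_1\subset\dots\subset V_d)$ in the tangent spaces. In the symplectic case we keep only the flags for which $V_{d-j}$ is the symplectic orthogonal of $V_j$, and by the symmetry of the singular values we may assume $i\leq d/2$.

A \emph{circle} is the set of flags obtained from a given one by varying only $V_i$ (together with $V_{d-i}$ in the symplectic case). It is the projective line of the Euclidean plane $V_{i+1}/V_{i-1}$, and we endow it with its normalized length. A conservative linear map $A$ sends circles to circles, with derivative
$$\rho(A,\xi)=J_{i-1}J_{i+1}/J_i^2,$$
where $J_j$ is the factor by which $A$ multiplies the volume of $V_j$. Therefore the formula
$$(A^*w)(\xi)=\rho(A,\xi)^{1/2}w(A\xi)$$
defines an isometry between the $L^2$-spaces of a circle and of its image. For a bounded Borel function $w$ on the flag bundle, let $\|w\|_*$ be the supremum of its $L^2$-norms on all circles. Conservative diffeomorphisms act isometrically for $\|\cdot\|_*$ through their derivatives. We claim that for a kick $u$, the operator $\cT w=\EE[(Du)^*w]$ satisfies
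\begin{equation}\label{e.gap}
\|\cT w\|_*\leq(1-c\theta^2)\|w\|_*.
\end{equation}

Fix a circle $\sigma$ over a point $x$. In an adapted orthonormal basis, the conservative linear group of $T_xM$ contains a copy of $\mathrm{SL}(2,\RR)$ which preserves $\sigma$ and acts on it in the standard way. Let $l_1,l_2$ be the elements of this copy given by
$$\exp\Big(c_1\theta\begin{pmatrix}1&0\\0&-1\end{pmatrix}\Big)\quad\text{and}\quad\exp\Big(c_1\theta\begin{pmatrix}0&1\\1&0\end{pmatrix}\Big),$$
with $c_1$ so small that (K-4) applies to them. Take four disjoint arcs of fixed length around their fixed points in $\sigma$. For some integer $q\leq C/\theta$, each $l_j^q$ sends the complement of its repelling arc into its attracting arc.

Let $v$ be a unit vector of $L^2(\sigma)$ and $\delta=\max_j\|l_j^*v-v\|$. Applying $l_j^q$ changes the probability measure $|v|^2d\xi$ by at most $2q\delta$ on any set. So the two arcs of $l_j$ together have mass at least $1-2q\delta$. This holds for $j=1$ and $j=2$, whence $q\delta\geq1/4$ and $\delta\geq c\theta$. By the parallelogram identity,
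$$\big\|\tfrac13(v+l_1^*v+l_2^*v)\big\|\leq1-c\theta^2.$$
By (K-4), the law of the jet of $u$ at $x$ dominates the average of the images of $\nu_x$ under $I$, $l_1$ and $l_2$. Applying the last inequality to $A^*w$ for each jet $(y,A)$, we see that this part of the law contributes at most $|\nu_x|(1-c\theta^2)\|w\|_*$ to the norm of $\cT w$ on $\sigma$. The remainder contributes at most $(1-|\nu_x|)\|w\|_*$. This proves~\eqref{e.gap}.

Let $A=D(g_N\circ\dots\circ g_1)(x)$. We apply~\eqref{e.gap} $N$ times, starting from the function $1$, and average over the circles above $x$. This gives
$$\EE\int\rho(A,\xi)^{1/2}d\xi\leq(1-c\theta^2)^N,$$
where $d\xi$ is the $K$-invariant probability measure on the flags at $x$. Write $A=k\operatorname{diag}(s_j)k'$. If $k'\xi$ belongs to a fixed small neighborhood of the standard flag, then $N_j(A)/2\leq J_j\leq N_j(A)$ for all $j$, so that $\rho(A,\xi)\geq s_{i+1}/(4s_i)$. Hence the integral is at least $c(s_{i+1}/s_i)^{1/2}$.
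\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.criterion}]
Fix $1\leq i<d$ and let $T=T_k$. Set
$$Y_T=2\varphi^i_T-\varphi^{i-1}_T-\varphi^{i+1}_T=\log\frac{s_i}{s_{i+1}}(Dg^T(x_0))\geq0.$$
On the event $\sep_T>2\Lambda r_k$, Lemma~\ref{l.decoupling} allows us to replace the kick of (\ref{t.criterion}-2) by a new independent copy at each of the $T$ iterations. Its strength satisfies $\theta^2T\geq T^{4/5}$. Proposition~\ref{p.growth}, applied conditionally on $(\Psi,\Psi',x_0)$, and Markov's inequality give a constant $c>0$ such that
\begin{equation}\label{e.start}
\PP(Y_T\leq cT^{4/5})\longrightarrow0\quad\text{as }k\to\infty.
\end{equation}

For a given $g$, the set $Z_g=\{\lambda_i=\lambda_{i+1}\}$ is invariant, and $2\Sigma_i-\Sigma_{i-1}-\Sigma_{i+1}$ vanishes on it. By subadditivity, each function $\varphi^j_T/T-\Sigma_j$ has a non-negative integral on every invariant set, in particular on $Z_g$ and on its complement. Therefore
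$$\int_{Z_g}\frac{Y_T}T\,dm\leq2\int_{Z_g}\Big(\frac{\varphi^i_T}T-\Sigma_i\Big)dm\leq2\int_M\Big(\frac{\varphi^i_T}T-\Sigma_i\Big)dm.$$
By Proposition~\ref{p.junction}, $\EE[Y_T\mathbf 1_{\{x_0\in Z_g\}}]\leq CT^{3/4}$. Together with~\eqref{e.start}, this yields
$$\PP(x_0\in Z_g)\leq\PP(Y_T\leq cT^{4/5})+CT^{-1/20}\longrightarrow0.$$
So $m(Z_g)=0$ almost surely.
\end{proof}

\section{Separation of orbits for a polynomial time (Theorem~\ref{t.separation})}\label{s.separation}

The perturbation $\tau_S$ is a random piecewise translation, which leaves the derivative unchanged along most orbits of length $T$. If the derivative of $F$ stays moderate along such an orbit, its close returns are almost translations, so that the effects of successive visits to the same place add up. If the derivative becomes large, it spreads the noise and makes a return unlikely.

We use the following parameters, where $\kappa$ is small compared with $\beta$:
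$$\omega=S^\kappa,\qquad a=\omega^3S,\qquad b=S^{1+\beta/4},\qquad\varepsilon=S^{\beta/10},$$
$$\Gamma=\omega^{-3d}T^3,\qquad H_0=S^{-\kappa}\Gamma^d,\qquad H=H_0^3.$$
We write $O^*(X)$ for a quantity bounded by $S^{-C\kappa}X$ when $S$ is small, with $C$ depending only on $d$. Thus $T$, $1/\omega$, $\Gamma$ and $H$ are $O^*(1)$. This notation is used finitely many times, and we choose $\kappa$ so that all the corresponding exponents $C\kappa$ are smaller than $\beta/100$.

\medskip\noindent\textbf{The perturbation.}
Divide $M$ into finitely many simplices and assign to each one a chart containing a neighborhood of it. The \emph{chart of a point} is the chart of its simplex, with an arbitrary Borel choice on the boundaries. In each simplex, take the grid cubes of side $S$ which are at distance at least $S^{1/2}$ from its boundary. The \emph{core} of a cube is the set of its points at distance at least $\omega S$ from its boundary. The \emph{inner core} is defined in the same way with $2\omega S$. The inner cores cover $M$ up to a set of measure $C\omega$.

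For each cube $Q$, let $v_Q$ and $v'_Q$ be uniform in the balls of radii $a$ and $b$ centered at $0$, all these vectors being independent. Consider the constant vector field $v_Q+v'_Q$. It has an affine Hamiltonian, or in the volume-preserving case an affine $(d-2)$-form as a potential, of size $O(aS)$ on $Q$. We multiply it by a cutoff which is supported in the interior of $Q$, equals $1$ at distance at least $\omega S/2$ from $\partial Q$, and has $j$-th derivatives $O((\omega S)^{-j})$. The resulting conservative field has first derivative $O(\omega)$ and second derivative $O(1/S)$. Let $\tau=\tau_S$ be its time-one map on each cube, and the identity elsewhere.

Then $\tau$ satisfies the announced bounds, and it is the translation by $v_Q+v'_Q$ on the core of $Q$. The orbits of $F\circ e\circ\tau$ satisfy, in charts,
\begin{equation}\label{e.pseudo}
x_{n+1}=F(x_n+\zeta_n),\qquad|\zeta_n|\leq CS.
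\end{equation}
Moreover $\zeta_n=v_Q+v'_Q+O(S^2)$ in the chart of $Q$ when $x_n$ lies in the core of $Q$.

\begin{proof}[Proof of Theorem~\ref{t.separation}]
A segment $z_0,\dots,z_N$ of an orbit of $F$ is called \emph{$H$-calm} if $\|DF^{n-j}(z_j)\|\leq H$ for all $0\leq j\leq n\leq N$. Once charts are chosen around the points $z_n$, we denote by $D_{j,n}$ the matrix of $DF^{n-j}(z_j)$.

\medskip\noindent\textbf{Step I. Linearization.}
Consider an $H$-calm segment with $N\leq T$, and $R\leq S^{1/2}$. If $y_{n+1}=F(y_n+\zeta_n)$ with $|y_0-z_0|\leq R$ and $|\zeta_n|\leq R$, then
\begin{equation}\label{e.linear}
y_n-z_n=D_{0,n}(y_0-z_0)+\sum_{j<n}D_{j,n}\zeta_j+O^*(R^{1+\beta}).
\end{equation}
In particular $|y_n-z_n|=O^*(R)$. Indeed, as long as $|y_j-z_j|\leq CTHR$ for $j<n$, the Taylor remainder at each step is $O^*(R^{1+\beta})$. These remainders are transported by matrices of norm at most $CH$, so their total contribution is $O^*(R^{1+\beta})$. This is smaller than $R$, and the induction continues.

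If all the $\zeta_n$ vanish, we also have
\begin{equation}\label{e.derivative}
DF^{n-j}(y_j)=D_{j,n}+O^*(R^\beta).
\end{equation}
To see this, write $DF(y_l)=D_{l,l+1}+E_l$ with $E_l=O^*(R^\beta)$ and expand the product. The terms with $q$ factors $E_l$ contribute at most $CH(CTH\max\|E_l\|)^q$.

The same estimates hold for $F^{-1}$ along the reversed segment, which is $H^{d-1}$-calm.

\medskip\noindent\textbf{Step II. Most calm returns are almost translations.}
Let $\cE$ be the set of points $z$ such that, for some $1\leq n\leq T$, the segment $z,\dots,F^n(z)$ is $H$-calm and
$$d(F^n(z),z)\leq S/\varepsilon,\qquad\|DF^n(z)-I\|>\varepsilon.$$
Here the derivative is read in the chart of $z$ at both ends. We claim that
\begin{equation}\label{e.exceptional}
m(\cE)\leq CT\varepsilon.
\end{equation}
Fix $n$, and cover $M$ by $CR^{-d}$ balls of radius $R=S^{1-\beta/3}$. As $\beta\leq1/2$, we have $R^{1+\beta}\leq S^{1+\beta/2}$. Suppose that one of the balls contains a point $z$ as above. By~\eqref{e.linear}, every point $y$ of that ball with $d(F^n(y),y)\leq S/\varepsilon$ satisfies
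$$|(DF^n(z)-I)(y-z)|\leq CS/\varepsilon.$$
These points lie in a slab of width $CS/\varepsilon^2$. Its relative measure in the ball is at most $CS/(\varepsilon^2R)=CS^{2\beta/15}\leq C\varepsilon$. Summing over the balls and over $n$ gives~\eqref{e.exceptional}.

Let us call $x_0$ \emph{calm} if the segment $x_0,\dots,F^T(x_0)$ is $H$-calm. A single return is enough to ensure this:

\begin{lemm}\label{l.calm}
Let $0\leq i<n\leq T$. Assume that $x_i$ and $x_n$ lie in the same cube, that $x_i\notin\cE$, and that the segment $x_i,\dots,F^{n-i}(x_i)$ is $H_0$-calm. Then $x_0$ is calm.
\end{lemm}

\begin{proof}
Set $z=x_i$ and $N=n-i$. By~\eqref{e.pseudo} and~\eqref{e.linear}, the point $F^N(z)$ is $O^*(S)$-close to $x_n$, hence to $z$. Since $z\notin\cE$, we get $\|DF^N(z)-I\|\leq\varepsilon$. By~\eqref{e.derivative}, on the ball of radius $S^{1/2}$ around $z$ we have $\|DF^N-I\|\leq2\varepsilon$, and the segments of length $N$ starting in this ball are $CH_0$-calm.

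Thus $F^N-\id$ is $2\varepsilon$-Lipschitz on the ball, and $T\varepsilon\to0$. It follows that the points $F^{qN}(z)$, $|q|\leq T+1$, stay $O^*(S)$-close to $z$, and that the derivatives of the iterates of $F^N$ between them are bounded by a constant. So the segment from $F^{-T}(z)$ to $F^T(z)$ is $CH_0^2$-calm. By Step I for $F^{-1}$, the point $x_0$ is $O^*(S)$-close to $F^{-i}(z)$. By~\eqref{e.derivative}, its segment of length $T$ is $CH_0^2$-calm, and hence $H$-calm.
\end{proof}

\medskip\noindent\textbf{Step III. Calm initial points.}
Let $(\bar x_n)$ be the orbit of $x_0$ when all the vectors $v'_Q$ are replaced by $0$, and let $z_n=F^n(x_0)$. Each of these points has law $m$. So, outside an event of probability $CT\omega+CT^2\varepsilon$, for all $n\leq T$ the point $\bar x_n$ lies in the inner core of a cube $Q_n$, and $z_n\notin\cE$. We fix a calm point $x_0$ and vectors $(v_Q)$ for which this holds. Only the vectors $v'_Q$ remain random.

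By Step I, $z_n$ is $O^*(S)$-close to $\bar x_n$, so that its chart is the chart of $Q_n$. We use these charts. We claim that $x_n$ lies in the core of $Q_n$ and that
\begin{equation}\label{e.fine}
x_n-\bar x_n=\sum_{j<n}D_{j,n}v'_{Q_j}+O^*(S^{1+\beta}).
\end{equation}
If the first assertion holds before time $n$, then~\eqref{e.fine} follows by subtracting the formulas~\eqref{e.linear} for the two orbits. Its right-hand side is $O^*(b)$, which is much smaller than $\omega S$, so the first assertion holds at time $n$.

Fix $i<n\leq T$. If $Q_i\neq Q_n$, then $d(x_i,x_n)\geq c\,\omega S>S^{3/2}$. Otherwise let $Q=Q_i=Q_n$, and let $\mathcal J$ be the set of times $j\leq T$ with $Q_j=Q$. For $j<j'$ in $\mathcal J$, the points $z_j$ and $z_{j'}$ are $O^*(S)$-close and $z_j\notin\cE$. Hence $\|D_{j,j'}-I\|\leq\varepsilon$. By~\eqref{e.fine},
$$x_n-x_i=Bv'_Q+w+O^*(S^{1+\beta}),$$
where $w$ does not depend on $v'_Q$ and
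$$B=\sum_{j\in\mathcal J,\ j<n}D_{j,n}-\sum_{j\in\mathcal J,\ j<i}D_{j,i}=qI+O(T\varepsilon).$$
Here $q\geq1$ is the number of elements of $\mathcal J$ in $[i,n)$. In particular $\|B^{-1}\|\leq2$. Given the other vectors, the inequality $d(x_i,x_n)\leq S^{3/2}$ therefore confines $v'_Q$ to a ball of radius $CS^{1+\beta/2}$. This has probability at most $CS^{\beta/4}$. Summing over the pairs $(i,n)$, we obtain
\begin{equation}\label{e.calm}
\PP(x_0\text{ is calm},\ \sep_T\leq S^{3/2})\leq CT\omega+CT^2\varepsilon+CT^2S^{\beta/4}.
\end{equation}

\medskip\noindent\textbf{Step IV. The other initial points.}
For $z\in M$, let $t(z)\leq\infty$ be the first time $t$ such that $\|DF^t(z)\|\geq\Gamma$. The segments starting at $z$ and of length at most $t(z)$ are $H_0$-calm.

Outside an event of probability $CT\omega+CT^2\varepsilon$, the points $x_0,\dots,x_T$ lie in cores and outside $\cE$. Suppose moreover that $x_0$ is not calm and that $\sep_T\leq S^{3/2}$. Then two of these points lie in the same cube. Choose such a pair $x_i,x_n$ with $n-i>0$ minimal. By minimality and by Lemma~\ref{l.calm}:
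\begin{itemize}
\item[$(*)$] the points $x_i,\dots,x_{n-1}$ lie in the cores of distinct cubes, $d(x_i,x_n)\leq CS$, and $t(x_i)<n-i$.
\end{itemize}
We bound the probability of $(*)$ for fixed $i$ and $n$. Since $x_i$ has law $m$ and is independent of $\tau$, we may take $i=0$ and fix $x_0=z$, with $t=t(z)<n$. By Lemma~\ref{l.decoupling}, we may use an independent copy of $\tau$ at each iteration. Let $(y_j)$ be the decoupled orbit. Let $w_j$ be the translation vector that the $j$-th copy assigns to the cube containing $y_j$; if there is no such cube, we draw an independent vector with the same law. The vectors $w_j$ are independent and identically distributed. Their density is at most $Ca^{-d}$, and their orthogonal projection on any line has density at most $C/a$.

Let $\mathcal A$ be the event that $y_0,\dots,y_t$ lie in cores. On $\mathcal A$, Step I shows that $y_j$ has the same chart as $z_j=F^j(z)$ for $j\leq t$, and that in these charts
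$$y_t=z_t+D_{0,t}w_0+\sum_{0<j<t}D_{j,t}w_j+O^*(S^{1+\beta}).$$
The error term is smaller than $a$, and $\|D_{0,t}\|\geq c\,\Gamma$. Condition on $w_1,\dots,w_{t-1}$ and project on the most expanded direction of $D_{0,t}$. We find, for every point $y$,
$$\PP(\mathcal A,\ |y_t-y|\leq2a)\leq C/\Gamma.$$
The vector $w_t$ is independent of $(y_0,\dots,y_t)$ and has norm at most $2a$. Hence the law of $y_t+w_t$, restricted to $\mathcal A$, has density at most $Ca^{-d}/\Gamma$. All the maps applied afterwards are independent of the past and preserve $m$, so the same bound holds for $y_n$. Thus $(*)$ has probability at most
$$C(S/a)^d/\Gamma=CT^{-3}.$$
Summing over the pairs $(i,n)$, we obtain
\begin{equation}\label{e.noncalm}
\PP(x_0\text{ is not calm},\ \sep_T\leq S^{3/2})\leq CT\omega+CT^2\varepsilon+C/T.
\end{equation}

\medskip
The right-hand sides of~\eqref{e.calm} and~\eqref{e.noncalm} do not depend on $F$ or $e$, and they tend to $0$ with $S$. Theorem~\ref{t.separation} is proved.
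\end{proof}

\section{Construction of the kicks}\label{s.kicks}

\begin{proof}[Proof of Proposition~\ref{p.kicks}]
Let $U_\theta=\{L\in G:\|L-I\|<\theta\}$. Its Haar measure is comparable to $\theta^{\dim G}$. Denote by $\mu_\theta$ the normalized restriction of the Haar measure to $U_\theta$.

We first work in the unit ball of $\RR^d$. By cutting off a Hamiltonian or a potential, each conservative affine vector field can be replaced by a conservative field which is supported in the open unit ball, agrees with it on the ball of radius $1/2$, and depends linearly on it. Take $L$ with law $\mu_\theta$, and an independent vector $v$ uniform in the ball of radius $2\theta$. Compose the time-one maps obtained from the fields $y\mapsto(\log L)y$ and $y\mapsto v$. This gives a random diffeomorphism supported in the unit ball, $C\theta$-close to the identity in $C^2$, and equal to $y\mapsto Ly+v$ on the ball of radius $1/4$.

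Let $s=r/C_1$ with $C_1$ large, and let $(z_p)$ be a maximal $s$-separated subset of $M$. In a chart around $z_p$, let $B_p$ be the Euclidean ball centered at $z_p$ of radius $C_2s$. The constant $C_2$ is chosen so that $B(z_p,2s)$ lies in the concentric ball $\frac14B_p$. In each $B_p$ we put an independent rescaled copy of the above diffeomorphism, and we attach its variables to $z_p$. The balls $B_p$ can be divided into a bounded number of families of pairwise disjoint balls. Each family defines a diffeomorphism of $M$, which we call a \emph{layer}, and $u$ is the composition of the layers. Property (K-1) is clear. Each layer moves points by $O(\theta s)$, so (K-2) holds if $C_1$ is large.

Fix $x$ and choose $p$ with $d(x,z_p)\leq s$. Condition on the layers applied before that of $B_p$. For small $\theta$ they send $x$ to a point $y_0\in\frac14B_p$, with a derivative $A_0$ which is bounded together with its inverse. After the next layer, the jet is $(Ly_0+v,LA_0)$, positions being read in the rescaled coordinates of $B_p$. Given $L$, the point $Ly_0+v$ is uniform in a ball of radius $2\theta$ which contains $B(y_0,\theta)$.

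This gives the upper bounds of (K-3) at this stage. It also shows that the law of $(Ly_0+v,L)$ dominates $2^{-d}$ times the product of the uniform measure on $B(y_0,\theta)$ and $\mu_\theta$. If $\|l-I\|\leq\theta/C_0$ with $C_0$ large, then $l'=A_0lA_0^{-1}$ belongs to $U_{\theta/3}$, and $U_{\theta/3}\,l'\subset U_\theta$. Hence $\mu_\theta$ dominates a fixed multiple of the right translate of $\mu_{\theta/3}$ by $l'$. Since $(Ll')A_0=(LA_0)l$, we get (K-4) at this stage.

The later layers are independent of the previous ones. They act on jets by composition on the left, which commutes with $(y,A)\mapsto(y,Al)$ and preserves both the volume and its product with the Haar measure. So (K-3) and (K-4) hold for $u$.
\end{proof}

\section{Prevalence in the class $C^1$}\label{s.c1}

In the $C^1$-topology the kicks may be much stronger, and Theorem~\ref{t.separation} is not needed.

\begin{proof}[Proof of Theorem~\ref{t.c1}]
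For $j\geq j_0$, take independent kicks $u_j$ of scale $2^{-j}$ and strength $j^{-2}$. The composition $h=\cdots\circ u_{j_0+1}\circ u_{j_0}$ converges in $C^1$, and it is $C/j_0$-close to the identity. Let $\nu$ be its law, for $j_0$ large.

For any conservative $C^1$-diffeomorphism $f$, the map $g=h\circ f$ contains all these kicks, so (\ref{t.criterion}-1) holds. Moreover Lemma~\ref{l.return} applies with every $\eta>0$, and in particular with $\gamma=1/40$. For $T_j=j^{20}$ it gives
$$\PP\big(\sep_{T_j}\leq\exp(-\sqrt j)\big)\longrightarrow0.$$
The kick $u_j$ has strength $T_j^{-1/10}$, and $2\Lambda2^{-j}\leq\exp(-\sqrt j)$ for large $j$. So (\ref{t.criterion}-2) holds as well, and Theorem~\ref{t.criterion} applies.
\end{proof}

\end{document}
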